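\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\Qpb}{\overline{\QQ}_p}
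\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\new}{\mathrm{new}}
\newcommand{\dR}{\mathrm{dR}}

\title[Hypersurfaces in abelian varieties without good reduction]{Hypersurfaces in abelian varieties over arithmetic rings, without good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample line bundle on an abelian scheme of any dimension over an arithmetic ring. We prove that only finitely many hypersurfaces in $|L|$, with arbitrary singularities, have the same Euler characteristic as all their reductions. We also prove finiteness for smooth hypersurfaces that may have bad reduction at any prime, provided the degenerations are nodal with thickness divisible by twice the degree of $L$. Both results follow from a finiteness theorem whose only hypothesis is that the cohomology of a cyclic cover is unramified.
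\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

The Shafarevich conjecture predicts that only finitely many varieties of a given type stay smooth over a given ring. A natural class of rings for this question is that of \emph{arithmetic rings}, the normal domains of characteristic zero that are finitely generated over $\ZZ$. For hypersurfaces in abelian varieties, two results stand out.

\begin{description}
\item[Lawrence--Sawin] Over a ring of $S$-integers, an ample linear system on an abelian scheme of dimension $g\geq 4$ has finitely many smooth members. The same is true for $g=3$ outside a sparse set of degrees \cite{LS}.
\item[Javanpeykar--Mathur] For $g\geq4$, this finiteness holds over every arithmetic ring \cite[Theorem~1.1]{JM}. The case of an abelian scheme defined over a number field is due to Javanpeykar--Litt \cite{JL}.
\end{description}

Kr\"amer--Maculan \cite{KM1,KM2} and Lu \cite{Lu} have since obtained results in higher codimension, under numerical conditions. All of these theorems require the variety and its reductions to be smooth. We show that, for hypersurfaces, both requirements can be removed.

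By a \emph{hypersurface} we mean an effective divisor, possibly reducible or non-reduced. The \emph{degree} of an ample line bundle $L$ on an abelian variety is $h^0(L)$. Let $A$ be an abelian scheme of relative dimension $g$ over an arithmetic ring $R$ with fraction field $K$. A hypersurface $X\subset A_K$ has a reduction $X_\fp$ at each height one prime $\fp$ of $R$, namely the special fibre of its closure. We write $e(-)$ for the $\ell$-adic Euler characteristic over an algebraic closure of the ground field. If $2\notin\fp$, a singular point of $X_\fp$ is a \emph{node of thickness $k$} if the closure of $X$ is given there, in relative \'etale coordinates, by $x_1^2+\dots+x_g^2=c$, where $c$ has valuation $k$ in the strict henselization of $R_\fp$.

\begin{theorem}[Main Result]\label{thm:main}
Let $R$ be an arithmetic ring with fraction field $K$, let $A$ be an abelian scheme over $R$ of relative dimension $g\geq1$, and let $L$ be an ample line bundle of degree $d$ on $A_K$. Each of the following sets is finite.
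\begin{enumerate}
\item The set of hypersurfaces $X\in|L|$ such that $e(X_\fp)=e(X)$ for every height one prime $\fp$ of $R$.
\item The set of smooth hypersurfaces $X\in|L|$ such that, for every height one prime $\fp$ of $R[1/2]$, each singular point of $X_\fp$ is a node of thickness divisible by $2d$.
\end{enumerate}
\end{theorem}

Either part contains \cite[Theorem~1.1]{JM}, with no restriction on the dimension. Part (1) says that every stratum of the Euler stratification of $|L|$ (cf.\ \cite{TW}) has finitely many integral points. It applies, for example, to hypersurfaces with exactly $\delta$ nodes in every fibre, and to relative normal crossings divisors. It becomes false if $e(X_\fp)$ is allowed to differ from $e(X)$ by one (Remark~\ref{rem:sharp}). In part (2) the primes of bad reduction are not confined to any finite set. The condition there is of the orbifold type considered for curves by Darmon and Granville \cite{DG}.

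We deduce Theorem~\ref{thm:main} from a statement that makes no assumption on the geometry of the reductions. It is analogous to the cohomological form of the Shafarevich conjecture for K3 surfaces \cite{Tak}. Suppose that we are given an integer $n>d$, an isogeny $\pi\colon A'\to A_K$, and an isomorphism $\pi^*L\cong M^{\otimes n}$ with $M$ ample of degree one. Such data exist over a finite extension of $K$ whenever $d\mid n$ (Lemma~\ref{lem:root}). Put $W=H^0(A_K,L)$, viewed inside $H^0(A',M^{\otimes n})$. For $0\neq s\in W$ and a power $q$ of $2$, define
\begin{equation}\label{eq:Y}
Y_{s,q}=\{(x,y)\ :\ x\in A',\ y\in M_{qx},\ y^n=s(qx)\neq0\}.
\end{equation}
The group $\mu_n\times A'[q]$ acts on this variety. We use the superscript ``new'' for the part of its cohomology on which $\mu_n$ acts by faithful characters. Fix a prime $\ell$ and set
\[
H(s,q)=H^g_c(Y_{s,q,\overline K},\QQ_\ell)^{\new}.
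\]

\begin{theorem}\label{thm:coh}
Let $R,A,L,\pi,M,n,\ell$ be as above, and let $q$ be a sufficiently large power of $2$. Then only finitely many hypersurfaces $X\in|L|$ have an equation $s$ such that $H(s,q)$ is unramified at every height one prime of $R[1/2n\ell]$.
\end{theorem}

The ambient variety may also vary. The next statement extends \cite[Theorem~5.2]{JM} from the smooth locus of the stack $\mathcal{AH}_{g,d}$ of abelian hypersurfaces to all of its Euler strata.

\begin{corollary}\label{cor:stack}
Let $g,d\geq1$ and let $R$ be an arithmetic ring. Up to isomorphism there are finitely many pairs $(P,X)$, where $P$ is a torsor under a $g$-dimensional abelian scheme over $R$ and $X\subset P$ is a relatively ample $R$-flat hypersurface of degree $d$ whose fibres all have the same Euler characteristic.
\end{corollary}

Our proofs are not effective, and we do not know the smallest modulus that can replace $2d$ in Theorem~\ref{thm:main}(2).

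\subsection*{Outline of proof}
The argument has four steps.
\begin{enumerate}
\item The new cohomology of $Y_{s,q}$ is well behaved even when $s$ defines a very singular hypersurface. We use this to show that each hypothesis of Theorem~\ref{thm:main} makes $H(s,q)$ unramified (Proposition~\ref{prop:unram}).
\item Because $M$ is a principal polarization, each character of $A'[q]$ picks out a single line of holomorphic top forms. Its Hodge norm is the convolution of $|s|^{-2/n}$ with the squared norm of a theta function. Fourier analysis then shows that, in any non-constant family, the monodromy group has many simple factors which move with the character (Proposition~\ref{prop:count}).
\item We apply the $p$-adic period map to these factors and prove that integral points are not dense (Proposition~\ref{prop:nondense}). This is done directly over $R$, so no persistence theorem is needed.
\item We show that points with unramified cohomology are integral on a partial compactification of a finite cover of their Zariski closure. This proves Theorem~\ref{thm:coh}.
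\end{enumerate}

Step (3) follows the method of Lawrence--Venkatesh \cite{LV}, including their use of purity to constrain subrepresentations. The idea of twisting by torsion characters of the ambient abelian variety, to make the centralizer of Frobenius small, is due to Lawrence--Sawin \cite{LS}. The papers \cite{LS,KM1} determine the monodromy group through convolution of perverse sheaves and then check inequalities between Hodge numbers. Here we never determine the group, and no such inequality is required. Step (1) rests on standard properties of cyclic covers, as in Esnault--Viehweg \cite{EV}.

\section{Cyclic covers and their specialization}

We begin with the existence of the data in Theorem~\ref{thm:coh}.

\begin{lemma}\label{lem:root}
Let $L$ be an ample line bundle of degree $d$ on an abelian variety $A$ over an algebraically closed field of characteristic zero.
\begin{enumerate}
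\item If $d\mid n$, there are an isogeny $\pi\colon A'\to A$ and an ample line bundle $M$ of degree one with $\pi^*L\cong M^{\otimes n}$.
\item If $n>d$, the pair $(A,\frac1nX)$ is klt for every $X\in|L|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may work over $\CC$. Choose a symplectic basis $e_i,f_i$ of $H_1(A,\ZZ)$ with $c_1(L)(e_i,f_i)=d_i$, so that $\prod d_i=d$. On the sublattice spanned by the $e_i$ and the $(n/d_i)f_i$, the form $c_1(L)$ is $n$ times a unimodular form. Since $\Pic^0$ is divisible, this proves (1).

Ein and Lazarsfeld \cite[Proposition~3.5]{EL} proved that $(A',\frac1kD)$ is log canonical for every $D\in|k\Theta|$ on a principally polarized abelian variety $(A',\Theta)$. Applying this to the isogeny of (1) with $n=d$, we find that $(A,\frac1dX)$ is log canonical. This implies (2).
\end{proof}

From now on we fix $A,L,\pi,M$ and $n>d$. The letter $q$ always denotes a power of $2$, and $X_s\subset A$ is the divisor of $s$. The variety $Y_{s,q}$ is a torsor under $\mu_n\times A'[q]$ over $A'\setminus\pi^{-1}(X_s)$. The new part of its cohomology is defined over $\QQ$: it is the kernel of the $n$th cyclotomic polynomial evaluated at a generator of $\mu_n$. Note that $H(s,q)$ is a direct summand of $H(s,2q)$.

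\begin{definition}
A hypersurface $X\subset A$ over an algebraically closed field is \emph{mild} if it has a log resolution, an isomorphism over $A\setminus X$, on which every component of the pullback of $X$ has multiplicity less than $n$.
\end{definition}

\begin{lemma}\label{lem:clean}
Suppose that the ground field is algebraically closed, that $2n\ell$ is invertible in it, and that $X_s$ is mild. Then $H^i_c(Y_{s,q},\QQ_\ell)^{\new}=0$ for $i\neq g$. On $H^g_c(Y_{s,q},\QQ_\ell)^{\new}$ the cup product is a perfect pairing, and the dimension of this space is $|(\ZZ/n)^\times|\,q^{2g}\deg(\pi)\,|e(X_s)|$.
\end{lemma}

\begin{proof}
Put $U=A'\setminus\pi^{-1}(X_s)$. Over $\overline\QQ_\ell$, the new part is the sum of the groups $H^*_c(U,\mathcal K)$, where $\mathcal K$ runs over the rank one local systems given by the characters of $\mu_n\times A'[q]$ that are faithful on $\mu_n$. Pull back the given log resolution along $\pi$. The local monodromy of $\mathcal K$ around a boundary component of multiplicity $k$ is the $k$th power of a faithful character of $\mu_n$. It is non-trivial because $0<k<n$. Hence $H^*_c(U,\mathcal K)\to H^*(U,\mathcal K)$ is an isomorphism. As $U$ is affine, Artin vanishing and Poincar\'e duality give the first two assertions.

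Finally, $\mathcal K$ and $\pi$ have order prime to the characteristic, since $\deg\pi=n^g/d$. The Euler characteristic of $\mathcal K$ is therefore $\deg(\pi)\,e(A\setminus X_s)=-\deg(\pi)\,e(X_s)$; see \cite{Ill}.
\end{proof}

\begin{proposition}\label{prop:unram}
Let $\OO$ be a strictly henselian discrete valuation ring in which $2n\ell$ is invertible. Suppose that $A,L,\pi,M$ are defined over $\OO$ and that $s$ is a section of $L$ with non-zero reduction. In each of the following cases, inertia acts trivially on $H(s,q)$ for every $q$.
\begin{enumerate}
\item Both geometric fibres of $X_s$ are mild, and they have the same Euler characteristic.
\item The integer $n$ is even and at least $4$, the generic fibre of $X_s$ is smooth, and each singular point of the special fibre is a node of thickness divisible by $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (2), blowing up the nodes gives a log resolution with multiplicities at most $2$. So the special fibre is mild in both cases. Write $Y=Y_{s,q}$, a smooth $\OO$-scheme, and let $Y_0$ be its geometric special fibre. The specialization map
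\[
H^g_c(Y_0,\QQ_\ell)^{\new}\longrightarrow H(s,q)
\]
has inertia-invariant image and respects cup products and traces. By Lemma~\ref{lem:clean} the pairing on the source is perfect. Hence the map is injective, and the orthogonal complement $C$ of its image is an inertia-stable complement. In case (1), the dimension formula gives $C=0$.

In case (2), let $Y^+$ be the proper $\OO$-scheme obtained by allowing $y=0$ in \eqref{eq:Y}. Since $\mu_n$ acts trivially on $Y^+\setminus Y$, the new cohomology of $Y^+$ is the new compactly supported cohomology of $Y$. The scheme $Y^+$ is smooth over $\OO$ except at the points above the nodes. So $C$ embeds in the sum of the groups of vanishing cycles at these points, and it is enough to show that inertia acts trivially on each of them.

By the assumption on thickness, $Y^+$ is \'etale locally given at such a point by $y^n=\sum x_i^2-b^n$ with $0\neq b\in\OO$. This is the quotient by $\mu_{n/2}^g$ of
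\[
Q=\Big\{y^n=\sum w_i^n-b^n\Big\}\subset\mathbb A^{g+1}_\OO,
\]
so it suffices to treat the vanishing cycles of $Q$ at the origin. The projective closure of $Q$ is smooth over $\OO$ away from that point, and its divisor at infinity is smooth over $\OO$. The special fibre of $Q$ is a cone, and hence acyclic. As in \cite[Exp.~XV, \S2.2]{SGA7}, it follows that the vanishing cycles are the reduced cohomology of the geometric generic fibre of $Q$. After rescaling by $b$, this fibre becomes that of $y^n=\sum w_i^n-1$. The latter scheme is the complement of a smooth divisor in a smooth proper $\OO$-scheme, so its cohomology is unramified.
\end{proof}

\section{The monodromy of a family of cyclic covers}\label{sec:mon}

\begin{definition}\label{def:family}
A \emph{family} over a field of characteristic zero consists of:
\begin{enumerate}
\item a smooth geometrically connected variety $Z^\circ$;
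\item a morphism $Z^\circ\to W\setminus\{0\}$, $z\mapsto s_z$, whose composite with the projection to $|L|$ is not constant;
\item a $\mu_n$-equivariant compactification $\overline Y_1$ of the varieties $Y_{s_z,1}$ which is smooth and projective over $Z^\circ$, maps to $A'$, and has a relative simple normal crossings divisor as its boundary.
\end{enumerate}
\end{definition}

Given (1) and (2), equivariant resolution of singularities provides (3) after shrinking $Z^\circ$. Pulling $\overline Y_1$ back along $[q]\colon A'\to A'$ gives a compactification $\overline Y_q$ of the varieties $Y_{s_z,q}$.

Let $\VV_q$ be the local system on $Z^\circ$ whose fibre at $z$ is the image of $H^g_c(Y_{s_z,q})^{\new}$ in $H^g(\overline Y_{q,z})$. By \cite[Proposition~8.2.7]{Del3}, it is also the new part of the kernel of restriction to the normalization of the boundary. This description involves only smooth projective morphisms, and we use it in Betti, \'etale and de Rham cohomology alike. The $\ell$-adic stalk of $\VV_q$ at $z$ is a quotient of $H(s_z,q)$, and $\VV_q$ is a summand of $\VV_{2q}$.

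In the rest of this section we fix a family over $\CC$. Then $\VV_q$ is a polarizable variation of Hodge structure admitting a lattice. We identify the characters of $A'[q]$ with the points $a\in A'[q]$, in such a way that the $a$-eigensheaf of $[q]_*\OO_{A'}$ is $t_a^*M\otimes M^{-1}$. We obtain a decomposition
\[
\VV_q\otimes\CC=\bigoplus_{a\in A'[q]}\VV_{q,a}.
\]
The fibre of $\VV_{q,a}$ is contained in the cohomology of $\overline Y_{1,z}$ with coefficients in a rank one local system. Triangulating $\overline Y_{1,z}$, we find an integer $h\geq1$, independent of $q$ and $a$, which bounds the rank of $\VV_{q,a}$.

\subsection{Top forms}
Give $M$ a hermitian metric with translation-invariant curvature, and let $\theta$ be a non-zero section of $M$. For $a\in A'(\CC)$ and $s\in W\setminus\{0\}$, put
\[
\nu_a(s)=\int_{A'}|\theta(x+a)|^2\,|s(x)|^{-2/n}\,dx.
\]
The integral converges by Lemma~\ref{lem:root}(2). Choose $z_0,z_1\in Z^\circ$ that define different hypersurfaces, and set
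\[
\rho(a)=\nu_a(s_{z_1})/\nu_a(s_{z_0}).
\]

\begin{lemma}\label{lem:norm}
For $a,b\in A'(\CC)$, the function $\log(\nu_a/\nu_b)$ is bounded on $W\setminus\{0\}$. The function $\rho$ is real analytic and non-constant on $A'(\CC)$.
\end{lemma}

\begin{proof}
All the pairs $(A,\frac1nX_s)$ are klt. By the theorem of Demailly--Koll\'ar \cite[Theorem~0.2]{DK}, the map $s\mapsto|s|^{-2/n}$ from $W\setminus\{0\}$ to $L^1(A')$ is therefore continuous. So $\nu_a/\nu_b$ is a positive continuous function on the compact space $|L|$, which proves the first assertion.

As a function of $a$, the integral $\nu_a(s)$ is the convolution of an integrable function with a real analytic one. Hence $\rho$ is real analytic.

We claim that no Fourier coefficient of $|\theta|^2$ vanishes. Write $A'=\CC^g/(\ZZ^g+\tau\ZZ^g)$ and $f(x)=\exp(\pi i\,x^t\tau x)$. Up to a translation and a positive scalar,
\[
|\theta(\tau\alpha+\beta)|^2=\Big|\sum_{k\in\ZZ^g}f(k+\alpha)e^{2\pi i k\cdot\beta}\Big|^2\qquad(\alpha,\beta\in\RR^g).
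\]
The Fourier coefficient of index $(j,k)\in\ZZ^g\times\ZZ^g$ is
\[
\int_{\RR^g}f(x+k)\overline{f(x)}\,e^{-2\pi i j\cdot x}\,dx.
\]
This is a Gaussian integral, so it is non-zero. If $\rho$ were constant, the functions $|s_{z_0}|^{-2/n}$ and $|s_{z_1}|^{-2/n}$ would thus have proportional Fourier coefficients. They would then be proportional, contrary to the choice of $z_0$ and $z_1$.
\end{proof}

\begin{lemma}\label{lem:line}
For $a\in A'[q]$, the classes in $F^g\VV_{q,a}$ on which $\zeta\in\mu_n$ acts by $\zeta^{-1}$ form a line bundle $\Lambda_a$ on $Z^\circ$. It has a nowhere vanishing holomorphic section whose squared $L^2$-norm at $z$ is $\nu_a(s_z)$.
\end{lemma}

\begin{proof}
Holomorphic $g$-forms on $\overline Y_{q,z}$ restrict to zero on the boundary components. They are the same as square-integrable holomorphic $g$-forms on $Y_{s_z,q}$. A form with the prescribed characters can be written as $\eta\,dx/y$, where $\eta$ is a section of $t_a^*M$ over $A'\setminus\pi^{-1}(X_{s_z})$. Its squared norm is a constant multiple of $\int|\eta|^2|s_z|^{-2/n}$.

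If this integral is finite, then $\eta$ is locally square-integrable and extends to $A'$. It is then a multiple of $t_a^*\theta$. Conversely, the integral is finite for $\eta=t_a^*\theta$. A suitable constant multiple of $t_a^*\theta\,dx/y$ is the required section.
\end{proof}

\subsection{Simple factors of the monodromy group}
Let $G$ be the identity component of the Zariski closure of the monodromy group of $\VV_q$. We work on the universal cover of $Z^\circ$, and use the following standard facts \cite[4.2.9]{Del2}, \cite{And}, \cite[III.A]{GGK}. The group $G$ is semisimple, it is normalized by the Hodge cocharacter at every point, and all the Hodge structures in the variation lie in one $G(\RR)$-orbit.

Write $\fg=\bigoplus_{i\in I}\fg_i$ for the decomposition of $\operatorname{Lie}G_\CC$ into simple ideals. The Hodge filtration on $\fg$ is defined by a cocharacter of the adjoint group. It is thus the direct sum of filtrations on the $\fg_i$, and $F^0\fg$ is parabolic. Call $i$ \emph{active} if $F^0\fg_i\neq\fg_i$. Put
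\[
T_i=\{a\in A'[q]\ :\ \fg_i\text{ acts non-trivially on }\VV_{q,a}\}.
\]
Each $T_i$ is non-empty, so $\dim\fg_i\leq h^2$. Each $a$ lies in at most $h$ of the sets $T_i$, because a semisimple subalgebra of $\mathfrak{gl}_h$ has rank less than $h$.

The line $\Lambda_{a,z}$ is stable under $F^0\fg$. It is therefore a highest weight line, and generates an irreducible $G$-module $S_a$ of dimension at most $h$. This module does not depend on $z$, since the lines $\Lambda_{a,z}$ lie in one $G(\RR)$-orbit. If $i$ is not active, then $\fg_i$ stabilizes the line, and so acts trivially on $S_a$.

\begin{lemma}\label{lem:same}
If $S_a\cong S_b$, then $\rho(a)=\rho(b)$.
\end{lemma}

\begin{proof}
An irreducible module has at most one line stable under a given parabolic subalgebra. So an isomorphism $S_a\to S_b$ carries $\Lambda_{a,z}$ to $\Lambda_{b,z}$ for every $z$, and defines a holomorphic isomorphism $\Lambda_a\cong\Lambda_b$ on the universal cover. The group $G(\RR)$ preserves $\int\alpha\wedge\overline\alpha$, and the Hodge structures lie in one orbit. Hence this isomorphism multiplies all $L^2$-norms by the same constant.

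By Lemma~\ref{lem:line}, the function $z\mapsto\log(\nu_a(s_z)/\nu_b(s_z))$ is pluriharmonic on $Z^\circ$. It is bounded by Lemma~\ref{lem:norm}, so it extends to a smooth compactification and is constant. Evaluating at $z_0$ and $z_1$ gives the result.
\end{proof}

Fix an odd integer $u\geq3$ and an integer $r\geq1$. Call $i\in I$ \emph{long} if $u^jT_i\neq T_i$ for all $1\leq j\leq r$. For $t\geq1$, let $I_t$ be the set of long $i$ with $|T_i|=t$.

\begin{proposition}\label{prop:count}
If $q$ is large enough in terms of the family, $u$ and $r$, then there is a $t$ such that $I_t$ is non-empty and at least $|I_t|/2h$ of its elements are active.
\end{proposition}

\begin{proof}
Put $w=u^{r!}$. If $i$ is not long, then $wT_i=T_i$. Let $c$ be an upper bound for the number of isomorphism classes of modules of dimension at most $h$ over any semisimple Lie algebra of dimension at most $h^2$. Define
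\[
\mathcal E=\{a\in A'(\CC)\ :\ \rho(w^ja)=\rho(w^{j'}a)\text{ for some }0\leq j<j'<4c\}.
\]
None of these equations holds identically. Otherwise the lift of $\rho$ to $\CC^g$ would satisfy $\rho(x)=\rho(x/w^{k(j'-j)})$ for all $k\geq0$, and would be constant by continuity. By Lemma~\ref{lem:norm}, the set $\mathcal E$ is thus closed and of measure zero. It does not depend on $q$, and the groups $A'[q]$ equidistribute. So $|\mathcal E\cap A'[q]|\leq q^{2g}/4$ for large $q$.

Let $\mathcal B$ be the set of $a\in A'[q]$ that lie in no $T_i$ with $i$ long and active. For $a\in A'[q]$, let $J(a)$ be the set of $i$ which are not long and satisfy $a\in T_i$. Then $J(wa)=J(a)$. If $w^ja\in\mathcal B$, then the action of $\fg$ on $S_{w^ja}$ factors through $\bigoplus_{i\in J(a)}\fg_i$. This algebra acts faithfully on $\VV_{q,a}$, so it has dimension at most $h^2$. By Lemma~\ref{lem:same}, the function $\rho$ takes at most $c$ values on those points $w^ja$ which lie in $\mathcal B$.

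Consequently, if $a\notin\mathcal E$, at most $c$ of the indices $0\leq j<4c$ satisfy $w^ja\in\mathcal B$. Summing over $a\in A'[q]$, we obtain
\[
4c\,|\mathcal B|\leq c\,q^{2g}+4c\,|\mathcal E\cap A'[q]|\leq 2c\,q^{2g}.
\]
Therefore
\[
\sum_{i\text{ long and active}}|T_i|\ \geq\ \frac{q^{2g}}2\ \geq\ \frac1{2h}\sum_{i\text{ long}}|T_i|.
\]
The result follows by grouping the terms according to the value of $|T_i|$.
\end{proof}

\section{Non-density of integral points}

Let $\cZ$ be a separated scheme of finite type over $R$. We say that a point $z\in\cZ(K)$ is \emph{integral} if it extends to an $\OO$-point for every injective homomorphism from $R$ to a discrete valuation ring $\OO$. Fix an embedding $\overline K\subset\CC$. The aim of this section is the following result.

\begin{proposition}\label{prop:nondense}
Consider a family over $K$ with base $Z^\circ$. Let $Z$ be a smooth variety containing $Z^\circ$ as a dense open subset, and suppose that every $\VV_q$ extends to a local system on $Z(\CC)$. Let $\cZ$ be a model of $Z$ over $R$. Then the set $\Xi$ of points of $Z^\circ(K)$ that are integral on $\cZ$ is not Zariski dense.
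\end{proposition}

We will use the Hermite--Minkowski theorem for arithmetic rings: such a ring has finitely many finite \'etale extensions of each degree. We will also use Faltings' lemma. It states that, for each $N$, there is a finite set of closed points of $\Spec R$ whose Frobenius traces determine a semisimple $N$-dimensional $\QQ_p$-representation of $\pi_1(\Spec R)$. See \cite[Chapter~VI]{FW} for both.

For a subspace $\fn$ of a space with a filtration $F$, write $\deg_F\fn=\sum_jj\dim\gr_F^j\fn$.

\begin{lemma}\label{lem:nilp}
Let $\fh$ be a simple Lie algebra over an algebraically closed field of characteristic zero. Let $\cF$ be the variety of filtrations of $\fh$ defined by a conjugacy class of non-trivial cocharacters of the adjoint group. If $\fn\subset\fh$ is a non-zero subalgebra consisting of nilpotent elements, then $\{F\in\cF:\deg_F\fn\geq0\}$ is a proper closed subset.
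\end{lemma}

\begin{proof}
The set is closed by semicontinuity. By Engel's theorem, $\fn$ lies in a Borel subalgebra. For general $F$, the parabolic $F^0$ contains an opposite Borel subalgebra, and then $F^1\cap\fn=0$. The intersection of all the $F^0$ is a proper ideal, hence zero. So $\fn\not\subset F^0$ for general $F$. These two conditions give $\deg_F\fn<0$.
\end{proof}

\subsection{Choice of parameters}
To prove Proposition~\ref{prop:nondense}, we may replace $R$ by a localization or by a finite \'etale extension. We may therefore assume the following.
\begin{itemize}
\item The scheme $B=\Spec R$ is smooth over $\ZZ[1/2n]$, and $\cZ$ is smooth over $B$.
\item The data $A,L,\pi,M$ extend over $B$. The family extends to an open subscheme $\cZ^\circ\subset\cZ$ which is dense in every fibre over $B$.
\item The algebraic closure $E$ of $\QQ$ in $K$ is Galois over $\QQ$, and the $E$-variety $B_\QQ$ has an $E$-point $b$.
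\end{itemize}
Let $x\in B$ be a closed point, and let $\OO_x$ be the ring of Witt vectors of its residue field. The homomorphisms $R\to\OO_x$ lifting $x$ form a polydisc, on which each non-zero element of $R$ has a nowhere dense zero set. By Baire's theorem, one of these lifts is injective.

By Bogomolov's theorem \cite{Bog}, the image of Galois in the automorphism group of the $2$-adic Tate module of an abelian variety over a number field contains an open subgroup of the homotheties. Apply this to the product of the $\Gal(E/\QQ)$-conjugates of $A'_b$. We obtain an element $\gamma\in\Gal(\overline E/E)$ acting on its Tate module as an odd integer $u\geq3$. With $h$ as in Section~\ref{sec:mon}, put
\[
\epsilon=\frac1{4h\,(gh^2+1)\,[E:\QQ]},
\]
and choose $r$ with $\epsilon r>h^4+\dim Z$. Take $q$ and $t$ as in Proposition~\ref{prop:count}, and put $m=|I_t|$. Multiplication by $u$ is induced by Galois conjugation of the characters, which permutes $I_t$ in cycles of length greater than $r$. So $m>r$, and
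\begin{equation}\label{eq:ineq}
\epsilon m-h^4m/r>\dim Z.
\end{equation}

The field generated over $E$ by the $q$-torsion of the conjugates of $A'_b$ is Galois over $\QQ$. By Chebotarev's theorem, there is a large prime $p$ whose Frobenius class in this field contains $\gamma$. Then $p$ splits completely in $E$, and Frobenius acts on $A'_b[q]$ as $u$ at every place above $p$. For each such place, choose an injective lift $\sigma\colon R\to\ZZ_p$ of the reduction of $b$. Let $\mathcal S$ be the set of these $[E:\QQ]$ embeddings.

For $\sigma\in\mathcal S$, the group $\Gal(\Qpb/\QQ_p)$ acts on $A'[q]$ through its unramified quotient, with Frobenius acting as $u$. Fix $\sigma_0\in\mathcal S$ and an isomorphism $\iota\colon\Qpb\to\CC$ such that $\iota\sigma_0$ is the given embedding of $K$.

\subsection{Galois representations}
Write $\VV$ for the $p$-adic realization of $\VV_q$. It is lisse on $\cZ^\circ[1/p]$. Every divisor in $\cZ\setminus\cZ^\circ$ dominates $B$, and by hypothesis $\VV$ is unramified along such divisors. By purity of the branch locus, $\VV$ extends to a lisse sheaf on $\cZ[1/p]$.

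Let $z\in\Xi$. The stalk $\VV_z$ is unramified at the height one primes of $R[1/p]$. By purity again, it is a representation of $\Pi=\pi_1(\Spec R[1/p])$. Let $x$ be a closed point of $\Spec R[1/p]$. Using an injective lift $R\to\OO_x$, we see that the trace of Frobenius at $x$ on $\VV_z$ is the trace on $\VV$ at one of the finitely many points of $\cZ$ over the residue field of $x$. Faltings' lemma now gives:
\begin{equation}\label{eq:fin}
\text{the semisimplifications of the $\VV_z$, $z\in\Xi$, fall into finitely many classes.}
\end{equation}

Extend coefficients to $\Qpb$. The Lie algebra of the geometric monodromy group is a lisse subsheaf $\fg\subset\End\VV$. Define the sets $T_i$ and $I_t$ for its simple ideals as before. The arithmetic fundamental group permutes the simple ideals, and acts on the sets $T_i$ through its linear action on $A'[q]$. This action commutes with multiplication by $u$. Hence
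\[
\fa=\bigoplus_{i\in I_t}\fg_i
\]
is a lisse subsheaf of $\End\VV$, with $m$ simple ideals in each stalk.

\subsection{Period maps}
Fix $\sigma\in\mathcal S$ and base change along it. On the formal completion of $\cZ^\circ$, the sheaf $\VV$ is a subsheaf of the cohomology of a smooth proper morphism, so it is crystalline \cite{GR}. By the purity theorem of Tsuji and Moon \cite[Theorem~1.1]{Moon}, a $p$-adic local system on the generic fibre of a smooth formal scheme is crystalline as soon as it is crystalline at the generic points of the special fibre. Thus $\VV$ and $\fa$ are crystalline on the formal completion of all of $\cZ$, and are associated with filtered $F$-isocrystals.

For a crystalline $\Qpb$-representation $V$ of $\Gal(\Qpb/\QQ_p)$, let $D(V)=D_{\mathrm{cris}}(V)$. This is a filtered $\Qpb$-vector space with a linear automorphism $\varphi$. The embedding $\Qpb\subset B_\dR$ gives an isomorphism, compatible with tensor operations,
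\begin{equation}\label{eq:comp}
D(V)\otimes_{\Qpb}B_\dR\cong V\otimes_{\Qpb}B_\dR.
\end{equation}
In particular, the simple ideals of $\fa_z$ correspond to those of $D(\fa_z)$.

Let $\Omega\subset\cZ(\ZZ_p)$ be a residue disc. Parallel transport identifies the Lie algebras $D(\fa_z)$, for $z\in\Omega$, with a single Lie algebra $\fd=\bigoplus_{i=1}^m\fd_i$, compatibly with $\varphi$. Let $\Phi(z)$ be the Hodge filtration on $\fd$ at $z$. It depends analytically on $z$. Call $\fd_i$ active if its filtration is non-trivial.

\begin{lemma}\label{lem:period}
With this notation, the following hold.
\begin{enumerate}
\item The automorphism $\varphi$ permutes the $\fd_i$ in cycles of length greater than $r$.
\item The map $\Phi$ takes values in a product $\cF=\prod\cF_i$, where $\cF_i$ is a point if $\fd_i$ is not active and is as in Lemma~\ref{lem:nilp} otherwise. If $\sigma=\sigma_0$, at least $m/2h$ of the $\fd_i$ are active.
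\item If $\Sigma\subset\cF$ is constructible of codimension greater than $\dim Z$, then $\Phi^{-1}(\Sigma)$ is not Zariski dense in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The projectors onto the simple ideals of $\fa_z$ span a permutation subrepresentation of $\End\fa_z$. It is crystalline with finite image, hence unramified. So $\varphi$ permutes the ideals as geometric Frobenius does. Frobenius replaces $T_i$ by $u^{\pm1}T_i$, and every $i\in I_t$ is long.

(2) We first compare $D(\fg_z)$ with the complex monodromy algebra, for $z\in Z^\circ$. By \cite[Theorem~1.1]{DLLZ}, the functor $D_\dR$ lifts to a tensor functor from de Rham local systems on $Z^\circ_{\QQ_p}$ to algebraic regular connections. It sends $\VV$ to its de Rham realization with the Gauss--Manin connection (see \cite[Theorem~1.10]{Sch} and \cite[\S4.1]{DLLZ}).

The geometric monodromy group of $\VV$ is reductive. It is therefore the pointwise stabilizer of its invariants $\mathbb T_0$ in some finite sum of tensor spaces of $\VV$. The sheaf $\mathbb T_0$ is pulled back from $\Spec\QQ_p$, so the corresponding connection is trivial. Hence the differential Galois group of the Gauss--Manin connection fixes $D(\mathbb T_{0,z})$, and its Lie algebra is contained in $D(\fg_z)$. Under $\iota$, this group becomes the Zariski closure of the topological monodromy group for the embedding $\iota\sigma$. The two Lie algebras thus have the same dimension, and are equal.

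For $V=\VV_z$, the isomorphism \eqref{eq:comp} is equivariant for $A'[q]$, so it preserves the sets $T_i$. It follows that $\iota$ identifies $D(\fa_z)$, with its filtration, with the ideal $\bigoplus_{i\in I_t}\fg_i$ of the complex monodromy algebra. At such a point $z$, the $p$-adic and complex period maps have the same formal expansion, since they are computed from the same connection. Assertion (2) now follows from the description of the Hodge filtration in Section~\ref{sec:mon} and from Proposition~\ref{prop:count}.

(3) We follow \cite[\S9]{LV}, and may assume $\Sigma$ closed. We use the following case of the Ax--Schanuel theorem of Bakker--Tsimerman \cite[Theorem~1.1]{BT}. Let $\check D$ be the $G(\CC)$-orbit of the Hodge filtration of $\VV_q$. If a subvariety of $\check D$ has codimension greater than $\dim Z$, then each analytic component of its preimage under the period map projects into a proper subvariety of $Z^\circ$. Since $\check D\to\cF$ is an equivariant surjection of homogeneous spaces, the same is true for $\Sigma\subset\cF$.

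The map $\Phi$ is rigid analytic on a closed polydisc containing $\Omega$. The preimage of $\Sigma$ in this polydisc has finitely many irreducible components. Let $C$ be one of them. If $C\subset Z\setminus Z^\circ$, it is not Zariski dense. Otherwise choose a point $z\in C\cap Z^\circ$.

Under $\iota$, the formal germ of $\Phi^{-1}(\Sigma)$ at $z$ becomes the formal germ of the preimage of a translate of $\Sigma$ under the complex period map. The complex germ has finitely many components. By the theorem just quoted, some non-zero algebraic function lies in its ideal. The corresponding $p$-adic function vanishes on the formal germ of $C$ at $z$, and hence on $C$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:nondense}}
It is enough to cover $\Xi$ by finitely many sets that are not Zariski dense. We may therefore restrict to points lying in a fixed residue disc for each $\sigma\in\mathcal S$. Write $D_\sigma,\fd_\sigma,\cF_\sigma,\Phi_\sigma$ for the corresponding objects.

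For $z\in\Xi$, consider the unipotent radical of the Zariski closure of the image of $\Pi$ in $\Aut(\fa_z)$. Its Lie algebra is a subalgebra of $\fa_z$. Let $\fn_{z,i}$ be its projection to the $i$th simple ideal $\fg_{z,i}$, and put
\[
\fn_z=\bigoplus_i\fn_{z,i},\qquad \fb_z=\bigoplus_{i\,:\,\fn_{z,i}=0}\fg_{z,i}.
\]
Both subspaces are stable under $\Pi$. Each $\fn_{z,i}$ is a subalgebra consisting of nilpotent elements. The unipotent radical acts trivially on $\fb_z$, so $\fb_z$ is a semisimple representation. By Lemma~\ref{lem:period}(2), one of the following two cases occurs.

\medskip\noindent\emph{Case 1: at least $m/4h$ active ideals of $\fd_{\sigma_0}$ lie in $D_{\sigma_0}(\fb_z)$.}

The representation $\fb_z$ is a sum of representations induced from simple ideals $\fg_{z,i}$. The stabilizer of such an ideal is open of index at most $m$ in $\Pi$, so there are finitely many possible stabilizers. As a representation of its stabilizer, $\fg_{z,i}$ is a semisimple subrepresentation of $\End\VV_z$. By \eqref{eq:fin}, there are thus finitely many possibilities for $\fb_z$, up to $\Pi$-equivariant linear isomorphisms that map simple ideals to simple ideals.

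Fix one of these classes, and fix the ideal $\mathfrak e=D_{\sigma_0}(\fb_z)\subset\fd_{\sigma_0}$. The filtrations $\Phi_{\sigma_0}(z)|_{\mathfrak e}$ then lie in one orbit of the group of linear automorphisms of $\mathfrak e$ that commute with $\varphi$ and permute the simple ideals. An element of the identity component of this group is determined by its restriction to one ideal in each $\varphi$-cycle. There are at most $m/r$ cycles, so the group has dimension at most $h^4m/r$.

On the other hand, each active ideal contributes a factor of positive dimension to $\cF_{\sigma_0}$. So $\Phi_{\sigma_0}(z)$ lies in a fixed constructible set of codimension at least $m/4h-h^4m/r$. By \eqref{eq:ineq} and Lemma~\ref{lem:period}(3), these points $z$ are not Zariski dense.

\medskip\noindent\emph{Case 2: at least $m/4h$ active ideals of $\fd_{\sigma_0}$ do not lie in $D_{\sigma_0}(\fb_z)$.}

We first show that
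\begin{equation}\label{eq:zero}
\sum_{\sigma\in\mathcal S}\deg D_\sigma(\fn_z)=0,
\end{equation}
where degrees are taken for the Hodge filtrations. By Katz--Lang \cite[Theorem~1]{KL}, the geometric fundamental group of $B_\QQ$ has finite image in the abelianization of the arithmetic one. So a positive power of the character $\det\fn_z$ comes from a character of $\Gal(\overline E/E)$. This character is crystalline above $p$. It is pure of weight zero at almost all places, because $\fn_z\subset\End\VV_z$ and $\VV_z\subset H^g(\overline Y_{q,z})$. Compose it with the transfer to get a character of $\Gal(\overline\QQ/\QQ)$. The result is crystalline at $p$, so it is a finite order twist of a power of the cyclotomic character. It has weight zero, so that power is trivial. As $p$ splits completely in $E$, its Hodge--Tate weight is a non-zero multiple of the left side of \eqref{eq:zero}. This proves \eqref{eq:zero}.

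By \eqref{eq:comp}, we have $D_\sigma(\fn_z)=\bigoplus_i\fn_{\sigma,i}$, where each $\fn_{\sigma,i}\subset\fd_{\sigma,i}$ is a subalgebra consisting of nilpotent elements. This sum is stable under $\varphi$. Let $\alpha$ be the number of pairs $(\sigma,i)$ with $\fd_{\sigma,i}$ active and $\fn_{\sigma,i}\neq0$. Then $\alpha\geq m/4h$. Call such a pair \emph{exceptional} if $\deg\fn_{\sigma,i}\geq0$, and let $\beta$ be the number of exceptional pairs.

The filtration on $\End\VV$ has its jumps in $[-g,g]$, so an exceptional pair contributes at most $gh^2$ to \eqref{eq:zero}. The other $\alpha-\beta$ pairs contribute at most $-1$ each, and all remaining pairs contribute zero. Thus $(gh^2+1)\beta\geq\alpha$. It follows that, for some $\sigma\in\mathcal S$, at least $\epsilon m$ pairs $(\sigma,i)$ are exceptional.

Let $\Sigma_\sigma\subset\cF_\sigma$ be the set of filtrations for which some $\varphi$-stable sum $\bigoplus\fn_i$ of subalgebras of nilpotent elements has at least $\epsilon m$ exceptional indices. Such a sum is determined by one summand in each $\varphi$-cycle, so these sums depend on at most $h^4m/r$ parameters. For a fixed sum, Lemma~\ref{lem:nilp} shows that each exceptional index imposes a proper closed condition on its own factor of $\cF_\sigma$. Hence $\Sigma_\sigma$ is constructible of codimension at least $\epsilon m-h^4m/r$.

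We have shown that $\Phi_\sigma(z)\in\Sigma_\sigma$ for some $\sigma$. By \eqref{eq:ineq} and Lemma~\ref{lem:period}(3), these points $z$ are not Zariski dense either. This completes the proof.\qed

\section{Proof of Main Theorem}

We begin with the cohomological statement.

\begin{proof}[Proof of Theorem~\ref{thm:coh}]
Let $\Xi_q\subset W\setminus\{0\}$ be the set of $s$ for which $H(s,q)$ is unramified in the stated sense. These sets decrease as $q$ grows. Suppose that each of them defines infinitely many hypersurfaces. Their Zariski closures are eventually equal. So there is an irreducible subvariety of $W\setminus\{0\}$, with non-constant image in $|L|$, in which every $\Xi_q$ has a dense intersection. It is geometrically irreducible, and a dense affine open subset $Z^\circ$ of it is the base of a family. We replace each $\Xi_q$ by its intersection with $Z^\circ$. We also localize $R$ so that it is regular and $2n\ell$ is invertible. By purity of the branch locus, $H(s,q)$ is then a representation of $\pi_1(\Spec R)$ for all $s\in\Xi_q$.

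\medskip\noindent\emph{Step 1: making the local monodromy unipotent for all $q$.}
Choose a smooth compactification $\overline Z$ of $Z^\circ$ with simple normal crossings boundary $\bigcup\Delta_j$. Take a disc transverse to $\Delta_j$ at a general point, and extend $\overline Y_1$ over it to a normal crossings degeneration that maps to $A'$. Its pullback along $[q]$ is a normal crossings degeneration of $\overline Y_q$ with the same multiplicities. By the monodromy theorem, there is thus an integer $N\geq1$, independent of $q$ and $j$, such that the $N$th power of the monodromy of $\VV_q$ around $\Delta_j$ is unipotent.

Along each of the finitely many boundary strata, the local fundamental group is of the form $\ZZ^J$. The subgroup acting unipotently on $\VV_q$ contains $N\ZZ^J$ and decreases as $q$ grows. So there is a $q_0$ such that every element of these local groups which is unipotent on $\VV_{q_0}$ is unipotent on every $\VV_q$.

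Choose a lisse $\ZZ_\ell$-lattice in $\VV_{q_0}$, and consider the finite \'etale cover of $Z^\circ$ that parametrizes bases of its reduction modulo $\ell^2$. Its fibres over the points of $\Xi_{q_0}$ have bounded degree and are unramified over $R$. By Hermite--Minkowski, they all split over one finite \'etale extension of $R$. Replace $R$ by this extension and $Z^\circ$ by a connected component of the cover. For $q\geq q_0$, replace $\Xi_q$ by its preimage. This is still a dense set of $K$-points, so $Z^\circ$ is geometrically connected.

Replace $\overline Z$ by a simple normal crossings compactification of the new $Z^\circ$ that maps to the old one. A loop around a new boundary component maps into one of the groups $\ZZ^J$. Its action on $\VV_{q_0}$ is quasi-unipotent and trivial modulo $\ell^2$, hence unipotent. It is therefore unipotent on every $\VV_q$.

\medskip\noindent\emph{Step 2: the partial compactification.}
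After enlarging $K$, we may assume that the $\Delta_j$ are geometrically irreducible. Let $N_j$ be the logarithm of the monodromy around $\Delta_j$. Let $Z\subset\overline Z$ be the complement of those $\Delta_j$ for which $N_j$ is non-zero on some $\VV_q$. Then every $\VV_q$ extends to $Z(\CC)$. Choose $q_1\geq q_0$ such that $N_j\neq0$ on $\VV_{q_1}$ for each removed component.

After localizing $R$, we may spread out $\overline Z$ to a smooth proper $R$-scheme $\overline{\cZ}$, with a relative simple normal crossings divisor $\bigcup\Delta_j$ over whose complement the family extends. Let $\cZ\subset\overline{\cZ}$ be the resulting model of $Z$. We claim that every $z\in\Xi_{q_1}$ is integral on $\cZ$.

Let $R\to\OO$ be an injection into a discrete valuation ring, which we may take to be strictly henselian. The point $z$ extends to $\overline{\cZ}(\OO)$. Let $\Delta_j$, $j\in J$, be the components that it meets, with multiplicities $a_j>0$. The $\ell$-adic sheaf $\VV_{q_1}$ is tame along the boundary, since the generic points of the $\Delta_j$ have characteristic zero. The intersection $\bigcap_{j\in J}\Delta_j$ is smooth over $R$. By Abhyankar's lemma \cite[Exp.~XIII, \S5]{SGA1}, the monodromy near the closed point of $z$ is therefore given by the same commuting operators $N_j$ as at a complex point of this intersection. The inertia group of $\OO$ acts on the stalk at $z$ by
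\[
\exp\Big(t_\ell(\,\cdot\,)\sum_{j\in J}a_jN_j\Big),
\]
where $t_\ell$ is the $\ell$-part of the tame character. This stalk is a quotient of $H(s_z,q_1)$, which is unramified. Hence $\sum a_jN_j=0$.

By Cattani--Kaplan \cite[Theorem~3.3]{CK}, all linear combinations of the $N_j$ with positive coefficients have the same monodromy weight filtration. As one of them is zero, they are all zero. Thus $N_j=0$ on $\VV_{q_1}$ for every $j\in J$. So $z$ meets no removed component, which proves the claim.

The set $\Xi_{q_1}$ is Zariski dense, and this contradicts Proposition~\ref{prop:nondense}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $d=1$, the linear system is a point, so assume $d\geq2$. We may replace $R$ by a localization or a finite \'etale extension.

In case (2), put $n=2d$. In case (1), resolution of singularities and noetherian induction give a finite stratification of $|L|$ such that the universal hypersurface has a simultaneous log resolution over each stratum. Spread out these resolutions, and let $n>d$ be a multiple of $d$ larger than all the multiplicities that occur. After localizing $R$, every geometric member of the linear system, over every point of $\Spec R$, is then mild.

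By Lemma~\ref{lem:root}, we may assume that $L,\pi,M$ are defined over $R$. We may also assume that $R$ is regular and that $2n\ell$ is invertible. The group $\Pic(R)$ is finitely generated \cite[Chapter~2, \S7]{Lang}, so it becomes trivial after a further localization. Every $X\in|L|$ then has an equation $s$ whose reduction is non-zero at every height one prime. If $X$ satisfies (1) or (2), then $H(s,q)$ is unramified for all $q$ by Proposition~\ref{prop:unram}. We conclude by Theorem~\ref{thm:coh}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stack}]
A pair $(P,X)$ determines an abelian scheme $A$ with a polarization $\lambda$ whose kernel has order $d^2$. By Faltings' theorem over arithmetic rings \cite[Chapter~VI]{FW}, there are finitely many such $(A,\lambda)$. Fix one. Over a finite \'etale extension $R'$ of a localization of $R[1/d]$, choose a line bundle $L$ on $A$ inducing $\lambda$.

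The points $x$ of $P_{R'}$ for which the divisor $\{a:a+x\in X\}$ has class $L$ form a torsor under $\ker\lambda$. By Hermite--Minkowski, all these torsors become trivial over one finite \'etale extension of $R'$. Theorem~\ref{thm:main}(1) now shows that the pairs $(P,X)$ fall into finitely many isomorphism classes over a fixed finite Galois extension $K'$ of $K$. Their automorphism groups are finite, and the first cohomology set of $\Gal(K'/K)$ with values in a finite group is finite. So there are finitely many classes over $K$.

Finally, an isomorphism of two pairs over $K$ extends over $R$. Indeed, the induced isomorphism of polarized abelian schemes extends because $R$ is normal. The compatible isomorphisms of torsors that match the classes of the two divisors form a torsor under $\ker\lambda$. This torsor is finite over $R$, so its $K$-points extend. The divisors then correspond by flatness.
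\end{proof}

\begin{remark}\label{rem:sharp}
The hypotheses of Theorem~\ref{thm:main} cannot simply be dropped. Suppose that $L$ is very ample, and choose a Lefschetz pencil in $|L|$. After localizing $R$, each member of the pencil over each residue field has at most one singular point, and that point is a node. The pencil has infinitely many smooth members $X$ over $K$, and all of them satisfy $|e(X_\fp)-e(X)|\leq1$ for every $\fp$. So equality is needed in part (1), and some condition on the thickness is needed in part (2).

Characteristic zero is needed too. Let $s_0+xs_1$ be a pencil with smooth generic member on an abelian variety over $\mathbb F_p$, and let $f\in\mathbb F_p[x]$ be a non-zero polynomial vanishing at the singular members. The sections $s_0+x^{p^k}s_1$, for $k\geq0$, define infinitely many smooth hypersurfaces over $\mathbb F_p[x,1/f]$.
\end{remark}

\begin{thebibliography}{DLLZ23}

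\bibitem[And92]{And} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem[BT19]{BT} B.~Bakker and J.~Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. 217 (2019).

\bibitem[Bog80]{Bog} F.~Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C.~R. Acad. Sci. Paris 290 (1980).

\bibitem[CK82]{CK} E.~Cattani and A.~Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982).

\bibitem[DG95]{DG} H.~Darmon and A.~Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. 27 (1995).

\bibitem[Del71]{Del2} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[Del74]{Del3} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

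\bibitem[DK01]{DK} J.-P.~Demailly and J.~Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem[DLLZ23]{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu and X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).

\bibitem[EL97]{EL} L.~Ein and R.~Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. 10 (1997).

\bibitem[EV92]{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem[FW84]{FW} G.~Faltings, G.~W\"ustholz et al., \emph{Rational points}, Aspects of Mathematics E6, Vieweg, 1984.

\bibitem[GGK12]{GGK} M.~Green, P.~Griffiths and M.~Kerr, \emph{Mumford--Tate groups and domains}, Ann. of Math. Studies 183, 2012.

\bibitem[GR24]{GR} H.~Guo and E.~Reinecke, \emph{A prismatic approach to crystalline local systems}, Invent. Math. 236 (2024).

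\bibitem[Ill81]{Ill} L.~Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P.~Deligne)}, Ast\'erisque 82--83 (1981).

\bibitem[JL19]{JL} A.~Javanpeykar and D.~Litt, \emph{Integral points on algebraic subvarieties of period domains: from number fields to finitely generated fields}, arXiv:1907.13536.

\bibitem[JM22]{JM} A.~Javanpeykar and S.~Mathur, \emph{Smooth hypersurfaces in abelian varieties over arithmetic rings}, arXiv:2205.09720.

\bibitem[KL81]{KL} N.~Katz and S.~Lang, \emph{Finiteness theorems in geometric classfield theory}, Enseign. Math. 27 (1981).

\bibitem[KM23]{KM1} T.~Kr\"amer and M.~Maculan, \emph{Arithmetic finiteness of very irregular varieties}, arXiv:2310.08485.

\bibitem[KM25]{KM2} T.~Kr\"amer and M.~Maculan, \emph{The Shafarevich conjecture for varieties with globally generated cotangent}, arXiv:2503.20570.

\bibitem[Lan83]{Lang} S.~Lang, \emph{Fundamentals of Diophantine geometry}, Springer, 1983.

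\bibitem[LS25]{LS} B.~Lawrence and W.~Sawin, \emph{The Shafarevich conjecture for hypersurfaces in abelian varieties}, Ann. of Math. 202 (2025).

\bibitem[LV20]{LV} B.~Lawrence and A.~Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).

\bibitem[Lu25]{Lu} F.~Lu, \emph{Special cases of the Shafarevich conjecture for complete intersections in abelian varieties}, arXiv:2506.14935.

\bibitem[Moo24]{Moon} Y.~S.~Moon, \emph{A note on purity of crystalline local systems}, Doc. Math. 29 (2024).

\bibitem[Sch13]{Sch} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, 1971.

\bibitem[SGA7]{SGA7} P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, 1973.

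\bibitem[Tak20]{Tak} T.~Takamatsu, \emph{On a cohomological generalization of the Shafarevich conjecture for K3 surfaces}, Algebra Number Theory 14 (2020).

\bibitem[TW24]{TW} S.~Telen and M.~Wiesmann, \emph{Euler stratifications of hypersurface families}, arXiv:2407.18176.

\end{thebibliography}

\end{document}
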